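\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\vp}{\varepsilon}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{The length of a $C^*$-algebra is at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every matrix of norm less than $1$ over a $C^*$-algebra is a product of four scalar contractions and three diagonal self-adjoint contractions. Hence Pisier's length, or similarity degree, never exceeds $3$, and it equals $3$ for every $II_1$ factor, with or without property $\Gamma$. It follows that $\|u\|_{cb}\le\|u\|^3$ for all bounded homomorphisms, that $\|\delta\|_{cb}\le3\|\delta\|$ for all derivations, and that every von Neumann algebra is hyperreflexive with constant $3$. In each statement the number $3$ is best possible. This gives the sharp form of OpenAI's recent solution of Kadison's similarity problem, which is not used in the proof.
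\end{abstract}

Let $A$ be a $C^*$-algebra and let $x\in M_n(A)$. Pisier [P1, P2] studied the factorizations
\begin{equation}\label{fact}
x=\alpha_0D_1\alpha_1\cdots D_d\alpha_d,
\end{equation}
in which the $\alpha_i$ are rectangular scalar matrices and the $D_i$ are diagonal matrices over $A$, of unrestricted sizes. The \emph{length} $\ell(A)$ is the least $d$ for which one can always achieve $\prod\|\alpha_i\|\prod\|D_i\|\le K\|x\|$, with $K$ independent of $n$ and $x$. For unital $A$, the \emph{similarity degree} $d(A)$ is the least exponent $\alpha$ for which an estimate $\|u\|_{cb}\le K\|u\|^\alpha$ holds for all bounded unital homomorphisms $u\colon A\to B(H)$.

Representations of unital algebras will be unital. Given a representation $\pi\colon A\to B(H)$ and $T\in B(H)$, put $\delta_T(a)=T\pi(a)-\pi(a)T$. The following results are due to Pisier [P1, P3], the third being a refinement of Kirchberg's theorem [Ki].

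\begin{theorem}\label{known}
Let $A$ be an infinite dimensional unital $C^*$-algebra.
\begin{itemize}
\item[(i)] $d(A)=\ell(A)\ge2$.
\item[(ii)] $d(A)=2$ if and only if $A$ is nuclear.
\item[(iii)] If $\|\delta_T\|_{cb}\le C\|\delta_T\|$ for all $\pi$ and $T$, then $d(A)\le C$.
\end{itemize}
\end{theorem}

Kadison [Ka] asked whether every bounded unital homomorphism $u\colon A\to B(H)$ is similar to a $*$-homomorphism. By Haagerup's theorem [H] this happens exactly when $u$ is completely bounded, and then $\|u\|_{cb}$ is the least condition number of a similarity. By [P1], it happens for all $u$ exactly when $\ell(A)<\infty$.

The bound $3$ is known for algebras without tracial states [H]. For $II_1$ factors with property $\Gamma$, Christensen's bound $44$ from [C2] was lowered to $5$ by Pisier [P2] and then to $3$ by Christensen [C3]. The last result was extended in [QHS, QS] to $II_1$ algebras with property $\Gamma$ and to separable $\mathcal Z$-stable algebras. Kadison's problem was solved in September 2026 by OpenAI [O], who proved that $\|\delta_T\|_{cb}\le C\|\delta_T\|$ always holds with an absolute constant $C$. This gives $\ell(A)\le C$, and hyperreflexivity of all von Neumann algebras with constant $2C$. No optimality is claimed there, and the constant in the main intermediate estimate of [O] exceeds $10^5$. To our knowledge, the length of a free group factor has remained unknown. We prove the following.

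\begin{theorem}\label{main}
Let $A$ be any $C^*$-algebra and let $x\in M_n(A)$ with $\|x\|<1$. Then
\[
x=\alpha_0D_1\alpha_1D_2\alpha_2D_3\alpha_3,
\]
where the $\alpha_i$ are scalar contractions and the $D_i$ are diagonal self-adjoint contractions with entries in $A$.
\end{theorem}

\begin{corollary}\label{cons}
Let $A$ be any $C^*$-algebra.
\begin{itemize}
\item[(i)] $\ell(A)\le3$. If $A$ is unital and not nuclear, then $\ell(A)=d(A)=3$. Every $II_1$ factor has length $3$.
\item[(ii)] Every bounded homomorphism $u\colon A\to B(H)$ satisfies $\|u\|_{cb}\le\|u\|^3$.
\item[(iii)] For every representation $\pi$, every bounded $\pi$-derivation $\delta\colon A\to B(H)$ satisfies $\|\delta\|_{cb}\le3\|\delta\|$.
\item[(iv)] For every von Neumann algebra $M\subset B(H)$ and every $T\in B(H)$,
\[
\dist(T,M)\le3\sup\{\|(1-p)Tp\| : p\in M'\text{ a projection}\}.
\]
\end{itemize}
If $A$ is unital and not nuclear, the number $3$ cannot be lowered in (ii), even at the cost of a constant factor, nor in (iii), nor in (iv) for the class of algebras $M=\pi(A)'$.
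\end{corollary}

The main case is that of a symmetry (a self-adjoint unitary) $x$ over a $II_1$ factor. After adjoining free semicircular elements, we diagonalize $x$ by a unitary $a$ whose entries are nearly combinations of words that begin and end with a semicircular letter (Lemma~\ref{diag}). We then replace each letter by a random sum of words of random lengths. After this substitution, second moments no longer detect where the original letters were joined (Lemma~\ref{random}). The rows of $a$ thus acquire nearly the same covariance as those of a diagonal matrix, and two families with the same covariance differ by a scalar matrix.

Several ingredients also occur in [O], where they serve to estimate commutators: Popa's free independence theorem, the pairing of a trace zero symmetry with a second, free one, and permutations of tensor factors. High powers of a product with an independent unitary were used in a similar spirit by Popa [Po1]. The treatment of properly infinite algebras and the passage from $A^{**}$ to $A$ are adapted from [P2, Lemma 5 and Remark 7].

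\medskip
We first set up a form of \eqref{fact} that behaves well under direct sums. Let $C_n(A)$ be the set of all matrices
\[
c^*Dc\qquad\text{with}\qquad c=\gamma\,G\,(\xi\otimes I_n),
\]
where $\xi\in\CC^m$ is a unit column vector, $\gamma\in M_{N,mn}(\CC)$ is a contraction, and $G\in M_{mn}(A)$ and $D\in M_N(A)$ are diagonal self-adjoint contractions. The integers $m,N$ are arbitrary. These are products of the kind required in Theorem~\ref{main}.

\begin{lemma}\label{perm}
(i) If $A=A_1\oplus A_2$, then $C_n(A_1)+C_n(A_2)\subset C_n(A)$.

(ii) If $\pi$ is a nondegenerate representation of $A$, then $\pi(C_n(A))$ is strongly dense in $C_n(\pi(A)'')$.
\end{lemma}

\begin{proof}
(i) Take $c_r^*D_rc_r\in C_n(A_r)$ with $c_r=\gamma_rG_r(\xi_r\otimes I_n)$, for $r=1,2$. On $\CC^{m_1}\otimes\CC^{m_2}\otimes\CC^2\otimes\CC^n$ let $G$ be the diagonal contraction with entries
\[
G(k_1,k_2,\pm,j)=G_1(k_1,j)\pm G_2(k_2,j).
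\]
Put $f_\pm=2^{-1/2}(1,\pm1)$ and $\xi=\xi_1\otimes\xi_2\otimes f_+$. Then
\[
G(\xi\otimes I_n)=J_1G_1(\xi_1\otimes I_n)+J_2G_2(\xi_2\otimes I_n),
\]
where $J_1(\zeta\otimes e)=\zeta\otimes\xi_2\otimes f_+\otimes e$ and $J_2(\zeta\otimes e)=\xi_1\otimes\zeta\otimes f_-\otimes e$. These are scalar isometries with orthogonal ranges. So $\gamma=\binom{\gamma_1J_1^*}{\gamma_2J_2^*}$ is a contraction and $\gamma G(\xi\otimes I_n)=\binom{c_1}{c_2}$. Now take $D=\diag(D_1,D_2)$.

(ii) Apply Kaplansky's density theorem to the entries of $G$ and $D$, and lift the approximants to self-adjoint contractions of $A$.
\end{proof}

Inner products are linear in the first variable, $\kb{\zeta}{\zeta'}$ is the operator $\langle\,\cdot\,,\zeta'\rangle\zeta$, and $\|\cdot\|_1$ is the trace class norm. Let $y$ be a matrix with $n$ columns and entries in a Hilbert space $\mathcal H$, and let $y_k\in\mathcal H^n$ be its rows. We put
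\[
\|y\|_2^2=\sum_{k,j}\|y_{kj}\|^2,\qquad \Cov(y)=\sum_k\kb{y_k}{y_k}\in B(\mathcal H^n).
\]
This applies in particular to matrices over a tracial von Neumann algebra, viewed inside its $L^2$-space. In that case $\|y^*\|_2=\|y\|_2$ and $\|ayb\|_2\le\|a\|\,\|y\|_2\|b\|$.

\begin{lemma}\label{cov}
If $y,y'$ both have $n$ columns, there is a scalar contraction $\gamma$ such that $\|y-\gamma y'\|_2^2\le\|\Cov(y)-\Cov(y')\|_1$.
\end{lemma}

\begin{proof}
Define operators $Y,Y'$ by $Ye_k=y_k$ and $Y'e_k=y'_k$. They have polar decompositions $Y=\Cov(y)^{1/2}U$ and $Y'=\Cov(y')^{1/2}U'$. Let $\gamma$ be the transpose of $U'^*U$. Then $\|y-\gamma y'\|_2$ is the Hilbert--Schmidt norm of
\[
Y-Y'U'^*U=\bigl(\Cov(y)^{1/2}-\Cov(y')^{1/2}\bigr)U.
\]
We conclude by the Powers--St\o rmer inequality [PS], which says that $\|\rho^{1/2}-\rho'^{1/2}\|_{HS}^2\le\|\rho-\rho'\|_1$ for positive trace class operators.
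\end{proof}

\begin{lemma}\label{easy}
Let $M$ be a von Neumann algebra and let $x\in M_n(M)$ be a self-adjoint contraction.

(i) If $M$ is properly infinite, then $x$ is in the strong closure of $C_n(M)$.

(ii) If $M=M_k(\CC)$, then $x\in C_n(M)$.
\end{lemma}

\begin{proof}
(i) There is a sequence of projections $p$ increasing to $1$ with $1-p\sim1$, so it suffices to show that $[px_{rs}p]\in C_n(M)$ for such a $p$. Choose $v_1,\dots,v_n\in M$ with $v_r^*v_s=\delta_{rs}p$ and $pv_s=0$. Then $h_s=v_s+v_s^*$ and $h'_s=iv_s-iv_s^*$ are self-adjoint contractions, and $v_s=(h_s-ih_s')/2$. Let $z=e^{2\pi i/n}$ and let $F=[n^{-1/2}z^{ks}]$ be the Fourier matrix. With
\[
G=\diag(h_s)\oplus\diag(h'_s),\qquad \xi=2^{-1/2}\tbinom11,\qquad \gamma=2^{-1/2}F\,(I_n,\,-iI_n),
\]
we get $c=F\diag(v_s)$. The elements $D(k)=\sum_{r,s}z^{k(r-s)}v_rx_{rs}v_s^*$, $1\le k\le n$, are self-adjoint contractions, and
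\[
(c^*Dc)_{rs}=\frac1n\sum_kz^{k(s-r)}v_r^*D(k)v_s=px_{rs}p.
\]

(ii) We use the normalized trace $\tr$. There are symmetries $h\in M$ with $\tr(h)^2=1$, and others with $\tr(h)^2\le k^{-2}$. Hence there is a random symmetry $h$, with law invariant under unitary conjugation, such that $\EE\tr(h)^2=k^{-2}$. By Schur's lemma the operator $\EE\kb hh$ on $L^2(M)$ is scalar on $\CC1$ and on its orthogonal complement. It has trace $1$ and equals $k^{-2}$ on $\CC1$, so it is $k^{-2}I$. By Carath\'eodory's theorem we may write $k^{-2}I=\sum_r\xi_r^2\kb{h_r}{h_r}$, with finitely many symmetries $h_r$ and a real unit vector $\xi$.

Put $G=\bigoplus_rh_r\otimes I_n$ and $y=G(\xi\otimes I_n)$, so that $\Cov(y)=k^{-2}I$ and $y^*y=1$. Right multiplication by $x$ is a self-adjoint contraction on the space of rows $L^2(M)^n$. Let $(\zeta_l)$ be an orthonormal basis of eigenvectors, and let $c$ be the matrix with rows $\zeta_l/k$. Then $cx=Dc$ for a real diagonal contraction $D$, and $\Cov(c)=\Cov(y)$. Since $c^*c$ is determined by $\Cov(c)$, we have $c^*c=1$ and so $x=c^*Dc$. Finally $c=\gamma y$ by Lemma~\ref{cov}.
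\end{proof}

The remaining case carries the whole difficulty.

\begin{proposition}\label{factor}
Let $M$ be a $II_1$ factor and let $x\in M_n(M)$ be a symmetry of trace zero. Then $x$ is in the $\|\cdot\|_2$-closure of $C_n(M)$.
\end{proposition}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $v\in M_n(A^{**})$ be unitary, and consider the symmetry
\[
x=\begin{pmatrix}0&v\\v^*&0\end{pmatrix}\in M_{2n}(A^{**}).
\]
We claim that $x$ is in the weak$^*$ closure of $C_{2n}(A^{**})$. By Lemmas~\ref{perm}(i) and \ref{easy}(i), it is enough to treat the component of $x$ over the finite summand $M$ of $A^{**}$. We still call it $x$.

Let $Z$ be the center of $M$ and let $E\colon M\to Z$ be the center valued trace. The tracial states of $M$ are exactly the $\varphi\circ E$ with $\varphi$ a state of $Z$. So for each character $\chi$ of $Z$ the trace $\chi\circ E$ is extreme, and its GNS representation generates a finite factor. The image of $x$ over this factor is a symmetry of trace zero. Fix $\eta>0$, and for $y\in M_{2n}(M)$ put
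\[
\Delta(y)=E\Bigl(\sum_{r,s}(x_{rs}-y_{rs})^*(x_{rs}-y_{rs})\Bigr)\in Z.
\]
By Proposition~\ref{factor} or Lemma~\ref{easy}(ii), together with Lemma~\ref{perm}(ii), there is $y\in C_{2n}(M)$ with $\chi(\Delta(y))<\eta$. This inequality persists on a clopen neighborhood of $\chi$ in the spectrum of $Z$. By compactness there are finitely many central projections $z_l$ with sum $1$, and elements $y_l\in C_{2n}(M)$, such that $z_l\Delta(y_l)\le\eta$. By Lemma~\ref{perm}(i), $y=\sum z_ly_l$ belongs to $C_{2n}(M)$, and $\Delta(y)\le\eta$. As $\eta\to0$ these contractions converge strongly to $x$, because the normal traces separate the positive elements of $M$ from $0$. This proves the claim. By Lemma~\ref{perm}(ii), $x$ is even in the weak$^*$ closure of $C_{2n}(A)$.

Let $\mathcal P\subset M_n(A)$ be the set of all products described in the theorem. It is balanced. It is also convex: take direct sums of the five inner factors, and put the square roots of the weights into $\alpha_0$ and $\alpha_3$. It contains the upper right corner of every element of $C_{2n}(A)$. Hence its weak$^*$ closure contains all unitaries of $M_n(A^{**})$, and therefore the whole unit ball. By the Hahn--Banach theorem, $\mathcal P$ is norm dense in the unit ball of $M_n(A)$.

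Finally, if $h\in A$ is a self-adjoint contraction, then $e_{rs}\otimes h\in\mathcal P$, since $h$ has a self-adjoint cube root. So $\mathcal P$ contains the ball of radius $1/(2n^2)$. A convex set with nonempty interior contains the interior of its closure, so $\mathcal P$ contains the open unit ball.
\end{proof}

We turn to Proposition~\ref{factor}. The entries of $x$ lie in a $II_1$ subfactor with separable predual, so we assume from now on that $(M,\tau)$ has separable predual.

We use the Fock space model of free semicircular elements (see [VDN, S]). For a finite set $I$ let
\[
\F_I=\bigoplus_{t\ge0}L^2(M)\otimes\bigl(\ell_2(I)\otimes L^2(M)\bigr)^{\otimes t},
\]
with $M$ acting on the first tensor factor. Let $\Omega$ be the vector $1\in L^2(M)$, and define $L_i\zeta=\Omega\otimes e_i\otimes\zeta$. Then
\begin{equation}\label{rel}
L_i^*bL_j=\delta_{ij}\tau(b)1,\qquad L_i^*b\Omega=0\qquad(b\in M).
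\end{equation}
The operators $s_i=L_i+L_i^*$ form a semicircular system free from $M$. Together with $M$ they generate a $II_1$ factor $\N_I\cong M*L(\mathbb F_{|I|})$, for which $\Omega$ is a cyclic trace vector. We identify $L^2(\N_I)$ with $\F_I$. Let $\K_I$ be the closed span of the vectors
\[
L_{i_1}b_1L_{i_2}\cdots b_{t-1}L_{i_t}\Omega\qquad(t\ge1,\ i_h\in I,\ b_h\in M).
\]
Note that these have no coefficient from $M$ at either end.

A \emph{polynomial} will be a finite sum of formal monomials $b_0X_{i_1}b_1\cdots X_{i_t}b_t$, with $b_h\in M$ and self-adjoint variables $X_i$, $i\in I$. We shall use two further results.

\begin{itemize}
\item[(A)] (Pimsner [Pi, Theorem 3.4].) If operators $\Lambda_i$, acting on a space where $M$ is represented, satisfy $\Lambda_i^*b\Lambda_j=\delta_{ij}\tau(b)1$, then there is a $*$-homomorphism $C^*(M,L_i)\to C^*(M,\Lambda_i)$ that fixes $M$ and sends $L_i$ to $\Lambda_i$. This is the universal property of the Toeplitz algebra of the correspondence $L^2(M)\otimes\ell_2(I)\otimes M$.
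\item[(B)] (Popa [Po2], [Po3, Theorem 0.1(a)].) For every separable von Neumann subalgebra of a tracial ultrapower $M^{\mathcal U}$, there is a diffuse abelian subalgebra of $M^{\mathcal U}$ free from it. Applying this $|I|$ times, we see that the inclusion $M\subset M^{\mathcal U}$ extends to a trace preserving embedding of $\N_I$.
\end{itemize}

If $L$ is an isometry and $L^*\zeta=0$, the $j$-th orthonormal polynomial of the semicircle law, evaluated at $L+L^*$, sends $\zeta$ to $L^j\zeta$. Expanding the sign function in these polynomials gives
\begin{equation}\label{sign}
\sgn(L+L^*)\zeta=\sum_{j\ge1}\lambda_jL^j\zeta,\qquad\sum_{j\ge1}\lambda_j^2=1.
\end{equation}
In particular each $\sgn(s_i)$ is a symmetry that belongs to $\K_I$.

\begin{lemma}\label{diag}
Let $x\in M_n(M)$ be a symmetry of trace zero, let $I=\{0,1,\dots,n^2\}$ and let $\eta>0$. There is a unitary $a\in M_n(\N_I)$ such that $axa^*$ is diagonal and the $\|\cdot\|_2$-distance from $a$ to $M_n(\K_I)$ is less than $\eta$.
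\end{lemma}

\begin{proof}
Let $\N\subset\N_I$ be the $II_1$ factor generated by $M$ and the $s_i$ with $i\ne0$. Write $\tau_n$ for the normalized trace of $M_n(\N_I)$. For $k\ge1$, let $\R_k$ be the closed span of the vectors $b_0L_{i_1}b_1\cdots b_{t-1}L_{i_t}\Omega$ with $t\ge k$ and all $i_h\ne0$. Then $M\R_k\subset\R_k$, and $s_i\R_{k+1}\subset\R_k$ for $i\ne0$.

Choose self-adjoint $h_1,\dots,h_{n^2}\in M_n(\CC)$ with $\operatorname{Tr}(h_ih_j)=\delta_{ij}/n$. Then $\sum h_iyh_i=\tr(y)I_n$ for $y\in M_n(\CC)$. Let $L=\sum_{i\ne0}h_i\otimes L_i$ act on $M_n(\F_I)$ by left multiplication. By \eqref{rel},
\[
L^*L=1,\qquad L^*xL=\tau_n(x)1=0,\qquad L^*(I_n\otimes\Omega)=0.
\]
Thus $L+L^*\in M_n(\N)$ is semicircular, and $V=\sgn(L+L^*)$ is a symmetry. Put $w=xV$. By \eqref{sign}, $V$ maps $\ker L^*$ into the range of $L$, and $x$ maps this range into $\ker L^*$. Hence, by induction,
\[
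w^k(I_n\otimes\Omega)=\sum_{j_1,\dots,j_k\ge1}\lambda_{j_1}\cdots\lambda_{j_k}\,xL^{j_1}\cdots xL^{j_k}(I_n\otimes\Omega).
\]
So the entries of $w^k$ lie in $\R_k$.

In particular $\tau_n(w^k)=0$ for all $k\ge1$, so the distribution of $w+w^*=xV+Vx$ has no atoms. This element commutes with both $x$ and $V$. Take spectral projections $q_1,\dots,q_n$ of it, with sum $1$ and trace $1/n$ each. Let $v\in M_n(\N)$ be a unitary with $vq_jv^*=e_{jj}$, and put
\[
g=\sgn(s_0),\qquad a=(I_n\otimes g)\,v\,w^k.
\]
For every $k$ the element $w^kxw^{-k}$ commutes with the $q_j$. Therefore $axa^*$ commutes with the $e_{jj}$, that is, it is diagonal.

Choose a matrix $y$ of polynomials in the $s_i$, $i\ne0$, with $\|v-y\|_2<\eta$, and let $k$ exceed the degrees of its entries. The entries of $yw^k$ then lie in $\R_1$. Since $\R_1\subset\ker L_0^*$, formula \eqref{sign} gives $g\R_1\subset\K_I$. Thus $(I_n\otimes g)yw^k$ belongs to $M_n(\K_I)$, and its distance to $a$ is $\|v-y\|_2<\eta$.
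\end{proof}

The next lemma is the main point. It produces random approximate embeddings that fix $M$ and give nearly the same covariance to all unit vectors of $\K_I$.

\begin{lemma}\label{random}
Let $I$ be a finite set. For each $\nu\ge1$ one can find a finite set $J$, a finite probability space, a positive operator $\rho$ of trace $1$ on $\F_J$, random self-adjoint elements $S_i\in\N_J$ $(i\in I)$ and a random isometry $\Theta\colon\F_I\to\F_J$, such that the following holds as $\nu\to\infty$.
\begin{itemize}
\item[(a)] For every matrix $P$ of polynomials, uniformly over the probability space,
\[
\|P(S)\|\le\|P(s)\|+o(1),\qquad\|P(S)-\Theta P(s)\|_2=o(1).
\]
Here $\Theta$ is applied entrywise.
\item[(b)] For all $\kappa,\kappa'\in\K_I$,
\[
\bigl\|\,\EE\kb{\Theta\kappa}{\Theta\kappa'}-\langle\kappa,\kappa'\rangle\rho\,\bigr\|_1=o(1).
\]
\end{itemize}
\end{lemma}

We begin with the choice of the parameters. Fix an orthonormal basis of $L^2(M)$ made of self-adjoint elements of $M$. Let $B$ be the set of its first $\nu$ elements, and put
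\[
\beta=\max_{b\in B}\|b\|\ge1,\qquad\vp=e^{-\nu}.
\]
Let $q\in(0,1)$ be random with density $\vp q^{\vp-1}$. Given $q$, let $t_1,t_2,\dots$ be independent, each taking the value $t\ge1$ with probability $q(1-q)^{t-1}$. The probability of a given value of $(t_1,\dots,t_k)$ is $\int_0^1q^k(1-q)^{t-k}\vp q^{\vp-1}\,dq$, where $t=t_1+\dots+t_k$. Hence, given $t$, the set of cuts
\[
C=\{t_1,\ t_1+t_2,\ \dots,\ t_1+\dots+t_{k-1}\}
\]
is a uniformly distributed $(k-1)$-element subset of $\{1,\dots,t-1\}$. The law of $t$ is
\[
\mu_k(t)=\binom{t-1}{k-1}\int_0^1\vp q^{k+\vp-1}(1-q)^{t-k}\,dq
=\frac{\vp\,(t-1)!}{(k-1)!\,(k+\vp)(k+1+\vp)\cdots(t+\vp)}\qquad(t\ge k).
\]
Thus $\mu_1(t)\le\vp/t$, and $\mu_k(t)/\mu_1(t)$ is constant for $t\ge k$. In other words, $\mu_k$ is $\mu_1$ (a Yule--Simon law) conditioned on $t\ge k$. It follows that
\begin{equation}\label{laws}
\sum_t|\mu_k(t)-\mu_1(t)|\le2k\vp,\qquad\sum_t\mu_k(t)\,t^{-1/2}\le(2k+3)\vp.
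\end{equation}
Choose successively integers $t_*\ge2$, $R$ and $m$ with
\begin{equation}\label{param}
\sum_{t>t_*}\mu_1(t)\le\vp,\qquad t_*\beta\le\vp\sqrt R,\qquad(|I|Rt_*)^2\le\vp m.
\end{equation}
In particular $R,m\ge\vp^{-2}$. Let $J$ be a set with $m$ elements.

A \emph{word of length $t$} is a sequence $W=(j_1,b_1,j_2,\dots,b_{t-1},j_t)$ with $j_h\in J$ and $b_h\in B$. We call the $j_h$ its letters. Put
\[
L(W)=L_{j_1}b_1\cdots b_{t-1}L_{j_t},\qquad s(W)=s_{j_1}b_1\cdots b_{t-1}s_{j_t},\qquad e(W)=L(W)\Omega.
\]
We write $WbW'$ for concatenation through $b\in B$. We also write $W^{1}=W$, and $W^{-1}$ for $W$ read backwards, so that $s(W)^*=s(W^{-1})$. The vectors $e(W)$ are orthonormal. Those of length $t$ span a subspace
\[
H_t\cong\ell_2(J)^{\otimes t}\otimes\ell_2(B)^{\otimes(t-1)}
\]
of $\F_J$, of dimension $m^t\nu^{t-1}$. We define
\[
\rho=\sum_{t\ge1}\mu_1(t)\,\frac{1_{H_t}}{\dim H_t}.
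\]
Random words $W_1,\dots,W_k$ will be called \emph{ideal} if their lengths are distributed as $t_1,\dots,t_k$ above and if, given the lengths, they are independent and uniformly distributed.

\begin{sublemma}\label{cuts}
Let $W_1,\dots,W_k$ be ideal words, let $b_h,b'_h\in B$ for $1\le h<k$, and let $\pi$ be a permutation of $\{1,\dots,k\}$. Put
\[
Q_\pi=\EE\,\kb{e(W_1b_1W_2\cdots b_{k-1}W_k)}{e(W_{\pi(1)}b'_1W_{\pi(2)}\cdots b'_{k-1}W_{\pi(k)})}.
\]
Let $\vartheta=1$ if $\pi$ is the identity and $b_h=b_h'$ for all $h$, and let $\vartheta=0$ otherwise. Then $\|Q_\pi-\vartheta\rho\|_1\le K_k\nu^k\vp$, where $K_k$ depends only on $k$.
\end{sublemma}

\begin{proof}
Condition on the total length $t$ and on the set of cuts $C$. There are then $m^t\nu^{t-k}$ equally likely $k$-tuples of words. So the conditional expectation of the rank one operator in question is $U_C/\dim H_t$, where
\[
U_C=\nu^{k-1}\,\Sigma_C\otimes Z_C\in B(H_t).
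\]
Here $Z_C$ is a partial isometry of $\ell_2(B)^{\otimes(t-1)}$, and $\Sigma_C$ is the unitary that permutes the factors of $\ell_2(J)^{\otimes t}$ according to the following permutation $\phi_C$. It sends the position of each letter in the first concatenation to its position in the second. Thus $\phi_C$ is a translation on each of the $k$ intervals into which $C$ cuts $\{1,\dots,t\}$.

Let $\tr$ be the normalized trace of $B(H_t)$. We claim that if $C$ and $C'$ are disjoint, then
\begin{equation}\label{disj}
\bigl|\tr\bigl((U_C-\vartheta)^*(U_{C'}-\vartheta)\bigr)\bigr|\le\nu^{2k}/m.
\end{equation}

Suppose first that $\pi$ is the identity. Then $U_C$ is the tensor product of the operators $\nu\kb{e_{b_h}}{e_{b'_h}}$, placed in the copies of $\ell_2(B)$ indexed by $C$, with identities elsewhere. So $\tr U_C=\vartheta$. Since $U_C$ and $U_{C'}$ act on different tensor factors, the left side of \eqref{disj} is zero.

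Suppose now that $\pi$ is not the identity, so that $\vartheta=0$. Then $\phi_C$ is not the identity either, and $\phi_C(l+1)\ne\phi_C(l)+1$ for some $l$. Such an $l$ lies in $C$, hence not in $C'$, and so $\phi_{C'}(l+1)=\phi_{C'}(l)+1$. Therefore $\Sigma_C^*\Sigma_{C'}$ is a nontrivial permutation of tensor factors. Its normalized trace is at most $1/m$, and \eqref{disj} follows.

For arbitrary $C,C'$ the left side of \eqref{disj} is at most $4\nu^{2k}$. Two independent copies $C,C'$ of the set of cuts meet with probability at most $k^2/t$. Averaging over both, and writing $\EE_C$ for the average over $C$ with $t$ fixed, we obtain
\[
\tr|\EE_CU_C-\vartheta|\le\bigl(\tr|\EE_CU_C-\vartheta|^2\bigr)^{1/2}\le2\nu^k\bigl(kt^{-1/2}+m^{-1/2}\bigr).
\]
Since $Q_\pi=\sum_t\mu_k(t)\,\EE_CU_C/\dim H_t$ and $m^{-1/2}\le\vp$, the result follows from \eqref{laws}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{random}]
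We choose random words $W_{i,r}$, for $i\in I$ and $1\le r\le R$, as follows. Draw $|I|R$ lengths as above, all with the same $q$, and replace each length $t$ by $\min(\max(t,2),t_*)$. Given these lengths, choose the words uniformly, subject to the condition that no letter occurs twice in the whole family.

Each length is altered with probability at most $2\vp$. By \eqref{param}, the condition on the letters excludes a proportion at most $\vp$ of the choices. So the joint law of any $k$ distinct members of the family is within $(2k+1)\vp$ of the ideal law in total variation. This remains true if some of them are read backwards.

Let $z_{i,r}$ be independent uniform fourth roots of unity, independent of the words. All these data take finitely many values. Put
\[
S_i=\frac1{\sqrt{2R}}\sum_{r=1}^R\sum_{\sigma=\pm1}z_{i,r}^\sigma\,s(W^\sigma_{i,r}),\qquad
\Lambda_i=\frac1{\sqrt{2R}}\sum_{r=1}^R\sum_{\sigma=\pm1}z_{i,r}^\sigma\,L(W^\sigma_{i,r}).
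\]
The $S_i$ are self-adjoint elements of $\N_J$.

By \eqref{rel} we have $L(W)^*bL(W)=\tau(b)1$, while $L(W)^*bL(W')=0$ when $W$ and $W'$ have different first letters. The words $W^\sigma_{i,r}$ have pairwise distinct first letters, since their lengths are at least $2$. Hence the $\Lambda_i$ also satisfy \eqref{rel}. Consequently
\[
\Theta\bigl(b_0L_{i_1}b_1\cdots L_{i_t}b_t\Omega\bigr)=b_0\Lambda_{i_1}b_1\cdots\Lambda_{i_t}b_t\Omega
\]
defines an isometry $\F_I\to\F_J$. It commutes with $M$ and intertwines $L_i,L_i^*$ with $\Lambda_i,\Lambda_i^*$. Using also (A), we get
\begin{equation}\label{exact}
P(\Lambda+\Lambda^*)\Omega=\Theta P(s)\Omega,\qquad\|P(\Lambda+\Lambda^*)\|\le\|P(s)\|,
\end{equation}
the first identity being understood entrywise.

\smallskip
\emph{Proof of (a).} Let $W=(j_1,b_1,\dots,j_t)$ have distinct letters, with $2\le t\le t_*$. Expand $s(W)$ using $s_j=L_j+L_j^*$. By \eqref{rel}, only the $t+1$ terms in which all the $L$'s precede all the $L^*$'s survive. The two extreme terms are $L(W)$ and $L(W^{-1})^*$. Each other term has the form $L(W')b_hL(W'')^*$, where $W'$ begins with $j_1$ and $W''$ begins with $j_t$, and it has norm at most $\beta$. Hence
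\[
s(W)=L(W)+L(W^{-1})^*+L_{j_1}Y_WL_{j_t}^*,\qquad\|Y_W\|\le t_*\beta.
\]
For the $2R$ words occurring in $S_i$, the first letters are distinct and so are the last letters. The remainders therefore have orthogonal ranges and orthogonal supports. This gives
\[
\|S_i-\Lambda_i-\Lambda_i^*\|\le t_*\beta/\sqrt{2R}\le\vp.
\]
Since $\|\Lambda_i\|=1$, we have $\|P(S)-P(\Lambda+\Lambda^*)\|=O(\vp)$ for each fixed $P$. Now (a) follows from \eqref{exact}.

\smallskip
\emph{Proof of (b).} The expression inside the norm is sesquilinear in $(\kappa,\kappa')$, with norm at most $2\|\kappa\|\|\kappa'\|$. So it suffices to treat vectors of the form
\[
\kappa=L_{i_1}b_1\cdots b_{k-1}L_{i_k}\Omega,\qquad\kappa'=L_{i'_1}b'_1\cdots b'_{k'-1}L_{i'_{k'}}\Omega,
\]
with $b_h,b'_h$ in our fixed basis of $L^2(M)$, since these form an orthonormal basis of $\K_I$. For large $\nu$ all $b_h,b'_h$ lie in $B$. The implied constants below depend only on $k$ and $k'$. We have
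\[
\Theta\kappa=(2R)^{-k/2}\sum_{r_1,\dots,r_k}\ \sum_{\sigma_1,\dots,\sigma_k}\Bigl(\prod_hz_{i_h,r_h}^{\sigma_h}\Bigr)\,
e\bigl(W^{\sigma_1}_{i_1,r_1}b_1\cdots b_{k-1}W^{\sigma_k}_{i_k,r_k}\bigr).
\]
The $(2R)^k$ words appearing here are distinct, as one sees by reading them from the left. Discard the terms in which $r_1,\dots,r_k$ are not all different. This changes $\Theta\kappa$ by a vector of norm at most $k/\sqrt R\le k\vp$. Do the same for $\Theta\kappa'$.

Now expand $\kb{\Theta\kappa}{\Theta\kappa'}$ and average over the $z_{i,r}$. In each term every $z_{i,r}$ has exponent $0$, $\pm1$ or $\pm2$. So a term survives, with its phase equal to $1$, exactly when $k=k'$ and there is a permutation $\pi$, necessarily unique, such that
\[
(i'_h,r'_h,\sigma'_h)=(i_{\pi(h)},r_{\pi(h)},\sigma_{\pi(h)})\qquad(1\le h\le k).
\]
For each $\pi$ with $i'_h=i_{\pi(h)}$ for all $h$, there are $(2R)^k(1-O(1/R))$ such terms. Apart from the factor $(2R)^{-k}$, the average of each of them over the words is within $O(\vp)$ of $Q_\pi$ in trace norm, by the total variation estimate above. Therefore
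\[
\EE\kb{\Theta\kappa}{\Theta\kappa'}=\sum_{\pi:\ i'=i\circ\pi}Q_\pi+O(\vp),
\]
the sum being empty if $k\ne k'$. In Sublemma~\ref{cuts}, the value $\vartheta=1$ occurs for exactly one term of this sum if $\kappa=\kappa'$, and for none otherwise. So the right side equals $\langle\kappa,\kappa'\rangle\rho+O(\nu^ke^{-\nu})$ in trace norm.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{factor}]
Fix $\eta>0$ and take $I$ and $a$ from Lemma~\ref{diag}. Then $x=a^*Da$, with $D$ a diagonal symmetry. Let $y$ be the orthogonal projection of $a$ onto $M_n(\K_I)$, so that $\|a-y\|_2<\eta$. Let $g=\sgn(s_0)$ and $y'=I_n\otimes g$, which also belongs to $M_n(\K_I)$.

Apply Lemma~\ref{random}, and denote by $p_\omega$ the masses of the points $\omega$ of the probability space. For $f\in M_n(\F_I)$, let $\widetilde f$ be the block column with blocks $\sqrt{p_\omega}\,\Theta_\omega f$. The map $f\mapsto\widetilde f$ is a linear isometry for $\|\cdot\|_2$. Let $\Gr(f)$ be the scalar matrix with entries $\sum_k\langle f_{kj},f_{kj'}\rangle$. If $f\in M_n(\K_I)$, then (b) gives
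\[
\Cov(\widetilde f)=\Bigl[\sum_k\EE\kb{\Theta f_{kj}}{\Theta f_{kj'}}\Bigr]_{j,j'}=\Gr(f)\otimes\rho+o(1)
\]
in trace norm. Since $a$ and $y'$ are unitary, $\Gr(a)=\Gr(y')=I_n$. Hence $\Gr(y')-\Gr(y)=\Gr(a-y)$, which is positive with trace less than $\eta^2$. By Lemma~\ref{cov}, for large $\nu$ there is a scalar contraction $\gamma$ such that
\begin{equation}\label{close}
\|\widetilde y-\gamma\,\widetilde{y'}\|_2<\eta.
\end{equation}

By Kaplansky's theorem, choose (independently of $\nu$) a matrix $\mathsf a$ of polynomials, a diagonal matrix $\mathsf D$ of self-adjoint polynomials and a self-adjoint polynomial $\mathsf g$, whose values at $s$ have norm less than $1$ and satisfy
\[
\|\mathsf a(s)-a\|_2<\eta,\qquad\|\mathsf D(s)-D\|_2<\eta,\qquad\|I_n\otimes\mathsf g(s)-y'\|_2<\eta.
\]
Then $P=\mathsf a^*\mathsf D\mathsf a-x$ satisfies $\|P(s)\|_2<3\eta$. Let $a_1$ be the block column with blocks $\sqrt{p_\omega}\,\mathsf a(S^\omega)$, and put
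\[
D_1=\bigoplus_\omega\mathsf D(S^\omega),\qquad G=\bigoplus_\omega I_n\otimes\mathsf g(S^\omega),\qquad\xi=(\sqrt{p_\omega})_\omega,\qquad c=\gamma G(\xi\otimes I_n).
\]
By (a), for large $\nu$ the matrices $a_1,D_1,G$ are contractions, so $c^*D_1c\in C_n(\N_J)$. Again by (a), for large $\nu$,
\[
\|a_1-\widetilde a\|_2<\eta,\qquad\|G(\xi\otimes I_n)-\widetilde{y'}\|_2<\eta,\qquad\|a_1^*D_1a_1-x\|_2=\|\EE P(S)\|_2<3\eta.
\]
The first two inequalities, together with \eqref{close} and $\|\widetilde a-\widetilde y\|_2<\eta$, give $\|a_1-c\|_2<4\eta$. Consequently
\[
\|c^*D_1c-x\|_2<11\eta.
\]

Fix such a $\nu$ and embed $\N_J$ in $M^{\mathcal U}$ by (B). Represent the finitely many entries of $G$ and $D_1$ by sequences of self-adjoint contractions of $M$, keeping $\gamma$ and $\xi$ unchanged. This yields a sequence $x_l\in C_n(M)$ with $\lim_{\mathcal U}\|x_l-x\|_2<11\eta$. Since $\eta$ is arbitrary, the proposition follows.
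\end{proof}

This completes the proof of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{cons}]
Part (i) follows from Theorems~\ref{known} and \ref{main}, since a $II_1$ factor has length at least $3$ by [P2, Remark 12]. Applying $u$ entrywise to the factorization gives (ii). Applying $\delta$ and the Leibniz rule gives three terms, each containing one $\delta(D_i)$. Thus
\begin{equation}\label{sa}
\|\delta\|_{cb}\le3\sup\{\|\delta(h)\| : h=h^*\in A,\ \|h\|\le1\},
\end{equation}
which implies (iii).

For (iv) we use the distance formula of Arveson and Christensen (see [C1]),
\[
\|\delta_T\|_{cb}=2\dist(T,\pi(A)').
\]
Take $A=M'$ in its identity representation. Its self-adjoint contractions are norm limits of convex combinations of symmetries $2p-1$, and
\begin{equation}\label{proj}
\|T(2p-1)-(2p-1)T\|=2\max\{\|(1-p)Tp\|,\ \|pT(1-p)\|\}.
\end{equation}
So (iv) follows from \eqref{sa}.

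Now let $A$ be unital and not nuclear, so that $d(A)=3$. The exponent in (ii) is optimal by the definition of $d(A)$, and the constant in (iii) is optimal by Theorem~\ref{known}(iii). Suppose that (iv) holds with a constant $C$ for all the algebras $\pi(A)'$. By \eqref{proj} and Kaplansky's theorem, $2\|(1-p)Tp\|\le\|\delta_T\|$ for every projection $p\in\pi(A)''$. The distance formula then gives $\|\delta_T\|_{cb}\le C\|\delta_T\|$, whence $C\ge3$.
\end{proof}

In [P2, Proposition 16] Pisier considered factorizations whose scalar factors do not depend on the matrix being factorized. They can even be chosen independently of the algebra.

\begin{corollary}\label{unif}
For each $n\ge1$ and $0<r<1$ there are scalar contractions $\alpha_0,\dots,\alpha_3$ with the following property. For every $C^*$-algebra $A$, every $x\in M_n(A)$ with $\|x\|\le r$ can be written as $\alpha_0D_1\alpha_1D_2\alpha_2D_3\alpha_3$, with $D_1,D_2,D_3$ diagonal self-adjoint contractions over $A$.
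\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} in the universal $C^*$-algebra generated by the entries of an $n\times n$ matrix of norm at most $r$. Then take the image of the factorization under the $*$-homomorphism sending this matrix to $x$.
\end{proof}

The algebra of bounded sequences $(x_k)$ with $x_k\in M_k(\CC)$ was suggested at the end of [P2] as a possible example of infinite length, which [O] ruled out. Since it is not nuclear, its length is exactly $3$.

Our argument relies on compactness and gives no estimate for the sizes of the matrices involved. This leaves the following open.

\medskip\noindent
\textbf{Question.} For fixed $r$, how fast must the sizes of the $\alpha_i$ in Corollary~\ref{unif} grow with $n$?

\end{document}
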